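\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\rk}{\mathrm{rank}}
\newcommand{\adj}{\mathrm{adj}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}{Hypothesis}
\renewcommand{\thehypothesis}{\Alph{hypothesis}}

\begin{document}

\title{A Hardness Theorem\\ for Overcomplete Tensor Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a large constant $p$, generic tensors of format $n\times n\times p$ have a unique decomposition up to rank about $pn/2$, but the known efficient algorithms stop at $2n$. We show that a barrier independent of $p$ is unavoidable, assuming that the public keys of the Unbalanced Oil and Vinegar signature scheme are pseudorandom (for every fixed imbalance, over prime fields). Namely, for every fixed $p$, no polynomial-time algebraic algorithm decomposes generic tensors of rank $(8+\epsilon)n$. The model contains the algorithms of Koiran and of Kothari, Moitra and Wein, and the latter is therefore optimal within a factor~4. Under a new and less tested hypothesis we replace $8$ by the optimal constant~$2$.

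For the format $n\times n\times n$ we construct pseudorandom tensors of rank $n^{1+\epsilon}$ from the hardness of random MinRank. Under this assumption, algebraic algorithms for generic tensors stop at rank $n^{1+\epsilon}$, far below the rank $n^{3/2}$ reached for random real tensors. Moreover, tensor rank over a finite field cannot be approximated within a factor $n^{1-\epsilon}$, and this exponent is optimal.
\end{abstract}

\section{Introduction}

In the tensor decomposition problem we are given the entries of
\begin{equation}\label{eq:decomp}
T=\sum_{i=1}^r u_i\otimes v_i\otimes w_i,\qquad u_i,v_i\in K^n,\ w_i\in K^p,
\end{equation}
and we must find the $r$ terms. An algorithm solves the problem for \emph{generic} tensors if it succeeds whenever the vectors $u_i,v_i,w_i$ lie outside the zero set of some nonzero polynomial. Over $\cc$, for fixed $p\geq3$ and large $n$, the terms are generically determined by $T$ up to $r=(p/2-1)n-O(1)$ \cite{strassen83,bco14}.

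Efficient algorithms cover a small part of this range. Simultaneous diagonalization works for $r\leq n$ \cite{lra93}. Koiran \cite{koiran25} gave the first efficient algorithm for a rank exceeding $n$ by a constant factor, reaching $4n/3$ with four slices. Kothari, Moitra and Wein \cite{kmw25} reached $(2-\epsilon)n$ with a number of slices depending only on $\epsilon$. Even for $p=n$, no efficient algorithm is known beyond $2n$. By contrast, $n\times n\times n$ tensors with \emph{random} real components can be decomposed up to $r\simeq n^{3/2}$ \cite{mss16}.

Is the obstacle in the problem or in the methods? The known barriers concern methods. Linear flattenings fail beyond rank $O(n)$ \cite{egow18}, and in fact beyond $2n$ \cite{lovitz26}. Rank-additive flattenings of degree $d$ fail beyond $C(d)n$ \cite{kmw25}. For random components, low-degree polynomials fail beyond $n^{3/2}$ \cite{wein23}. Kothari, Moitra and Wein suggested that the generic problem may be inherently harder than the random one, while pointing out that their bounds exclude neither non-additive flattenings nor commuting extensions. In this paper we give reductions to generic decomposition from well studied cryptographic problems. The reductions are unconditional, and the resulting lower bounds are conditional.

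\subsection{Hardness theorem.}

Our assumption comes from the Unbalanced Oil and Vinegar (UOV) signature scheme \cite{kpg99}. A public key with parameters $o<n/2$, over a finite field of odd characteristic, is generated as follows. Draw a uniform $(n-o)\times o$ matrix $R$, and let the \emph{oil space} $O$ be the column space of $\binom{I_o}{R}$. Output $o$ independent symmetric matrices of size $n$, each uniform subject to the condition that its bilinear form vanishes on $O\times O$.

\begin{hypothesis}[oil and vinegar]\label{hyp:uov}
For every fixed $\delta\in(0,1)$, UOV keys with $o=\lfloor(1-\delta)n/2\rfloor$ are pseudorandom over the odd prime fields.
\end{hypothesis}

Pseudorandom means indistinguishable from uniform by Boolean circuits of polynomial size (Definition~\ref{def:pr}). This distinguishing problem is the usual key-hiding assumption for UOV and its variants \cite{mayo21}; see also \cite{lqtz26} for alternating forms. The balanced case $\delta=0$ was broken by Kipnis and Shamir \cite{ks98}. For fixed $\delta>0$, all attacks that we know of take exponential time \cite{kpg99,beullens21}. Implementations use one value of $\delta$ and a small field, whereas we need all fixed $\delta$ and primes of polynomial bit size. On the other hand, we use only a constant number of the $o$ matrices.

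\begin{theorem}[simple form of the hardness theorem]\label{th:main}
Assume Hypothesis~\ref{hyp:uov}. For every fixed $p$ and $\epsilon>0$, and every $r=r(n)\geq(8+\epsilon)n$, no polynomial-time algebraic algorithm recovers the terms of a generic tensor~\eqref{eq:decomp} of format $n\times n\times p$.
\end{theorem}

Algebraic algorithms are defined in Section~\ref{sec:model}, and a more precise statement is given in Theorem~\ref{th:precise}. For $p\geq19$ the hard range overlaps the range of generic uniqueness, and for large $p$ it covers almost all of it.

We do not know how to replace $8$ by $2$ under Hypothesis~\ref{hyp:uov}. We can do so under the following hypothesis. It says that a direct sum of two known tensors cannot be recognized after a change of bases and the deletion of a small fraction of the rows and columns. Products of matrices and tensors are taken slice by slice.

\begin{hypothesis}[hidden direct sum]\label{hyp:sum}
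Fix any $p$ and $\delta\in(0,1)$, and let $n=\lfloor(2-\delta)d\rfloor$. For uniform tensors $X_1,X_2$ of format $d\times d\times p$ and uniform matrices $G_i$ of size $n\times d$ and $H_i$ of size $d\times n$, the triple
$$(X_1,\ X_2,\ G_1X_1H_1+G_2X_2H_2)$$
is pseudorandom over the odd prime fields.
\end{hypothesis}

\begin{theorem}\label{th:sharp}
Under Hypothesis~\ref{hyp:sum}, the conclusion of Theorem~\ref{th:main} holds for $r\geq(2+\epsilon)n$.
\end{theorem}

This matches the algorithm of \cite{kmw25}. Hypothesis~\ref{hyp:sum} is new and has not been subjected to cryptanalysis, so it deserves less confidence than Hypothesis~\ref{hyp:uov}.

\subsection{Tensors with $n$ slices and worst case complexity.}

For $p=n$ we use the MinRank problem. Let $\rho$ be a nondecreasing function.

\begin{hypothesis}[MinRank with rank $\rho$, over a set $\cF$ of finite fields]\label{hyp:mr}
Let $M_1,\ldots,M_{n-1}$ be uniform matrices of size $n$, let the scalars $s_i$ be uniform, and let $E$ be uniform among the matrices of rank at most $\rho(n)$. Then $(M_1,\ldots,M_{n-1},\sum_i s_iM_i+E)$ is pseudorandom over $\cF$.
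\end{hypothesis}

MinRank with about $n$ matrices of size $n$ has been studied since the cryptanalysis of HFE \cite{ks99,bardet20}. The known algorithms take superpolynomial time as soon as $\rho=\omega(\log n)$; see \cite{cmv25} for a survey and for a search-to-decision reduction over $\ff_2$.

\begin{theorem}\label{th:cubic}
Assume Hypothesis~\ref{hyp:mr} over $\cF$ with $\rho=\lceil n^{\gamma}\rceil$, for every fixed $\gamma>0$. Let $\epsilon>0$.
\begin{itemize}
\item[(i)] If $\cF$ contains the odd prime fields, no polynomial-time algebraic algorithm recovers the terms of a generic tensor~\eqref{eq:decomp} of format $n\times n\times n$ with $r\geq n^{1+\epsilon}$.
\item[(ii)] For $K\in\cF$, no polynomial-time algorithm approximates the rank of $n\times n\times n$ tensors over $K$ within a factor $n^{1-\epsilon}$.
\item[(iii)] For $K\in\cF$, no polynomial-time algorithm writes every such tensor of rank at most $n^{1+\epsilon}$ as a sum of at most $n^2/4$ rank one terms.
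\end{itemize}
\end{theorem}

Parts (ii) and (iii) apply to arbitrary randomized algorithms, algebraic or not. The exponent in (ii) is optimal: if the slices of $T$ span a space of dimension $c$, then $c\leq\rk(T)\leq nc$. For comparison, computing the rank is NP-hard \cite{hastad90}, and so is approximating it within any factor below $1+1/1852$ \cite{swernofsky18}.

\subsection{Our approach: from oil spaces to commutators.}

A decomposition algorithm yields an easily computed nonzero polynomial that vanishes on \emph{all} tensors of rank less than $r$, including very special ones. We show that no such polynomial exists. In the language of algebraic natural proofs \cite{fsv18,gkss17}, which adapts that of Razborov and Rudich \cite{rr97}, the tensors of rank at most $(8+\epsilon)n$ form a hitting set.

We start from an arbitrary tensor and make it more and more special, in ways that an easily computed polynomial cannot notice. There are three steps, and each accounts for a factor 2.
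\begin{enumerate}
\item From the oil space we obtain a small subspace that the slices barely expand. Splitting off such subspaces repeatedly, we replace the tensor by a restriction of a direct sum of $2^p$ unrelated blocks.
\item Using the oil space again, we replace these blocks by restrictions of a single tensor, whose slices are multiplied by all $2^p$ sign patterns.
\item The slices of the resulting direct sum are commutators $[F_k,Y]$, where $Y$ does not depend on $k$ and the $F_k$ are simultaneously diagonalizable. Its rank is therefore at most twice its size, whatever the value of $p$.
\end{enumerate}
The last step is unconditional. It is a mass production phenomenon, like the one found by Uhlig \cite{uhlig74} for Boolean circuits.

\subsection{Model of computation.}\label{sec:model}

Following \cite{koiran25,kmw25}, we work over $\mathbb{Q}$, $\mathbb{R}$ or $\cc$ and count arithmetic operations, comparisons and eigenvalue computations as exact atomic steps. Rational constants and coin flips are allowed. We add one requirement, and call such an algorithm \emph{algebraic} if \emph{at least one} of the vectors $u_i$ that it outputs is computed from a bounded number of eigenvalues, nested or not. Any number of other eigenvalues may be used in comparisons and in the rest of the output.

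The algorithms of \cite{lra93,koiran25,kmw25} satisfy this requirement. They reduce the problem to a diagonalization by linear algebra, and a component is read off a single eigenvector. Our bounds for generic tensors do not cover numerical algorithms that return an approximation, or algorithms that inspect the bits of a rational input.

\subsection{Organization of the paper.}

Section~\ref{sec:prelim} introduces hitting sets. The rank bound for direct sums is proved in Section~\ref{sec:twist}, and the hitting set theorems in Section~\ref{sec:hitting}. In Section~\ref{sec:algo} we turn decomposition algorithms into equations and deduce Theorems~\ref{th:main} and~\ref{th:sharp}. Section~\ref{sec:cubic} contains the proof of Theorem~\ref{th:cubic} and some open problems.

\section{Preliminaries}\label{sec:prelim}

We identify a tensor of format $a\times b\times p$ with the tuple $T=(T_1,\ldots,T_p)$ of its $a\times b$ slices. A tensor \emph{of size $n$} has format $n\times n\times p$. We have $\rk(T)\leq r$ if and only if $T_k=U^TD_kV$ for all $k$, where the $D_k$ are diagonal of size $r$ and $U,V$ do not depend on $k$. For matrices $G$ and $H$, the tensor $GTH=(GT_1H,\ldots,GT_pH)$ is a \emph{restriction} of $T$. Clearly $\rk(GTH)\leq\rk(T)$. The direct sum $X\oplus X'$ of two tensors with $p$ slices has the $p$ block diagonal slices $X_k\oplus X'_k$.

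\begin{definition}\label{def:pr}
Let $\cF$ be a set of finite fields. A family of distributions on spaces $K^N$, with $K\in\cF$, is \emph{pseudorandom over $\cF$} if the following holds for every constant $t$. When $N$ is large enough and $\log|K|\leq N^t$, no Boolean circuit of size $N^t$ distinguishes the distribution from the uniform one with advantage $N^{-t}$.
\end{definition}

For an integer polynomial or polynomial map $P$, let $\tau(P)$ be the least number of additions, subtractions and multiplications needed to compute $P$ from its variables and the constant 1. An \emph{equation} for $V\subseteq\cc^N$ is a nonzero integer polynomial $P(y,z)$ such that $P(y,z)=0$ for all $y\in V$ and all values of the auxiliary variables $z$.

\begin{definition}
A family of sets $V\subseteq\cc^N$ is \emph{hitting} if, for every constant $t$, no member of the family with $N$ large enough has an equation $P$ with $\tau(P)\leq N^t$.
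\end{definition}

We will simply say that $V$ is hitting, the family being understood. The whole space is hitting. If $V$ is hitting, then so is any set whose Zariski closure contains $V$, and so is $V\times\cc^M$ for polynomially bounded $M$. The next lemma is the algebraic form of the hybrid argument.

\begin{lemma}[substitution]\label{lem:subst}
Let $g:\cc^N\times\cc^M\to\cc^{N'}$ be an integer polynomial map, where $N$ and $N'$ are polynomially related and $\tau(g)$ is polynomially bounded. If the image of $g$ is hitting and $V\subseteq\cc^N$ is hitting, then $g(V\times\cc^M)$ is hitting.
\end{lemma}
\begin{proof}
Let $P(y,z)$ be nonzero with $\tau(P)$ polynomially bounded. Then $P(g(x,x'),z)$ is nonzero because the image of $g$ is hitting. Its complexity is polynomially bounded, so it is not an equation for $V$.
\end{proof}

In particular, deleting coordinates from a hitting set leaves a hitting set, provided that the dimensions remain polynomially related. In all our applications this condition on dimensions is evident, and the lemma is used a constant number of times.

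\begin{lemma}\label{lem:prime}
Let $g$ be an integer polynomial map with $M$ inputs and $N$ outputs. Suppose that there are distributions supported on the sets $g(\ff_q^M)$ which are pseudorandom over the odd prime fields $\ff_q$. Then $g(\cc^M)$ is hitting.
\end{lemma}
\begin{proof}
Let $P(y,z)$ be an equation for $g(\cc^M)$ with $\tau(P)\leq s=N^t$. By induction on $s$, the degree of $P$ is at most $2^s$ and the absolute values of its coefficients add up to at most $2^{2^s}$. A nonzero coefficient thus has at most $2^s$ prime divisors. By Chebyshev's estimate, for large $s$ there are more than $2^s$ primes between $2^{s+2}$ and $2^{2s}$. Choose one of them, $q$, such that $P$ is nonzero modulo $q$.

The identity $P(g(x),z)=0$ holds over $\zz$, so $P$ vanishes modulo $q$ whenever $y\in g(\ff_q^M)$. For uniform $y$ and $z$, it is nonzero with probability at least $3/4$ by the Schwartz--Zippel lemma. Fix the best $z$. Evaluation of $P$ modulo $q$ is then a distinguisher of polynomial size with advantage at least $3/4$. This is impossible for large $N$.
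\end{proof}

\section{Direct sums of small rank}\label{sec:twist}

For a tensor $X$ and a sign pattern $\sigma\in\{-1,1\}^p$, let $X^\sigma=(\sigma_1X_1,\ldots,\sigma_pX_p)$. A generic $X$ of size $d$ has rank about $pd/2$. In the direct sum of all the $X^\sigma$, the cost per block drops to $2d$.

\begin{theorem}\label{th:twist}
Let $X$ be any tensor of format $d\times d\times p$ over a field of characteristic different from 2. Then
$$\rk\Big(\bigoplus_{\sigma\in\{-1,1\}^p}X^\sigma\Big)\leq 2^{p+1}d.$$
\end{theorem}
\begin{proof}
Let $E_k$ and $\Phi_k$ be the operators on $(K^2)^{\otimes p}$ that act on the $k$-th factor by
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ respectively, and trivially on the other factors. The $k$-th slice of the direct sum is $E_k\otimes X_k$. Put
$$F_k=\Phi_k\otimes I_d,\qquad Y=\frac12\sum_{l=1}^p \Phi_lE_l\otimes X_l.$$
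For $l\neq k$, the operator $\Phi_k$ commutes with $\Phi_lE_l$. Moreover $\Phi_k^2=I$ and $\Phi_kE_k\Phi_k=-E_k$. Hence
$$F_kY-YF_k=E_k\otimes X_k.$$
The $F_k$ are commuting involutions, so one change of basis turns them all into diagonal matrices $D_k$, of size $2^pd$. It turns $Y$ into some matrix $Y'$, and the $k$-th slice into
$$D_kY'-Y'D_k=\begin{pmatrix}I&-Y'\end{pmatrix}\begin{pmatrix}D_k&0\\0&D_k\end{pmatrix}\begin{pmatrix}Y'\\I\end{pmatrix}.$$
This is a decomposition with $2^{p+1}d$ terms.
\end{proof}

\section{Hitting set theorems}\label{sec:hitting}

The number $p$ of slices is fixed throughout this section. Our goal is the following result.

\begin{theorem}\label{th:hitting}
Assume Hypothesis~\ref{hyp:uov}. For every $\epsilon>0$, the set of complex tensors of size $n$ and rank at most $(8+\epsilon)n$ is hitting.
\end{theorem}

We assume Hypothesis~\ref{hyp:uov} until the end of Section~\ref{sec:hitproof}. Let $\cV(n,b,e)$ be the set of tensors $T$ of size $n$ for which there is a subspace $Y\subseteq\cc^n$ with
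$$\dim Y=b,\qquad \dim(T_1Y+\cdots+T_pY)\leq e.$$
Here $e$ need not be an integer. This set is Zariski closed, since the condition on the pair $(T,Y)$ is closed and the Grassmannian is projective. We also define
$$\cZ(n,\delta)=\cV(n,a,n-a),\qquad\text{where } a=\lfloor(1-\delta)n/2\rfloor.$$
Thus $T\in\cZ(n,\delta)$ if and only if its slices have a common $a\times a$ block of zeros after a change of basis on each side.

\subsection{From symmetric forms to arbitrary slices.}

The matrices in a UOV key are symmetric. We remove the symmetry by multiplying them together. This relies on the observation behind the attacks of \cite{ks98,kpg99}: a quotient $S_0^{-1}S$ of two key matrices nearly preserves the oil space.

\begin{lemma}\label{lem:zero}
For every fixed $\delta\in(0,1)$, the set $\cZ(n,\delta)$ is hitting.
\end{lemma}
\begin{proof}
Let $\delta'=\delta/(4p+2)$ and $o=\lfloor(1-\delta')n/2\rfloor$. The matrices of a key have the form
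$$\begin{pmatrix}-BR-R^TB^T-R^TCR&B\\B^T&C\end{pmatrix}$$
with $C$ symmetric and $R$ common to all of them. Keys are therefore parametrized by an integer polynomial map. By Lemma~\ref{lem:prime}, the set of complex keys is hitting in the space of tuples of symmetric matrices. We keep only $2p+1$ of the matrices, call them $S_0,S_1,\ldots,S_p,S'_1,\ldots,S'_p$, and apply the map $g$ defined by
$$T_k=S_k\,\adj(S_0)\,S'_k\qquad(1\leq k\leq p).$$
The complexity $\tau(g)$ is polynomially bounded \cite{berkowitz84}. On arbitrary symmetric matrices, $g$ has a dense image. Indeed, we can take $S_0=I_n$, and any diagonalizable matrix $Q\Lambda Q^{-1}$ is the product of the symmetric matrices $Q\Lambda Q^T$ and $Q^{-T}Q^{-1}$. By Lemma~\ref{lem:subst}, it remains to show that $g$ maps keys into $\cZ(n,\delta)$.

The polynomial $\det S_0$ does not vanish identically on keys: take $R=0$ and let $S_0$ be the antidiagonal permutation matrix. Since $\cZ(n,\delta)$ is closed, we may assume that $S_0$ is invertible. Let $O^\perp=\{x: x^Ty=0\text{ for all }y\in O\}$, a space of dimension $n-o$. Every key matrix maps $O$ into $O^\perp$. In particular $S_0^{-1}O^\perp=O\oplus J$ for some subspace $J$ of dimension $n-2o$. Therefore
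$$T_kO\subseteq S_k(O\oplus J)\subseteq O^\perp+S_kJ.$$
So the slices map $O$ into a common subspace of codimension at least
$$o-p(n-2o)\geq \frac n2-(2p+1)\Big(\frac{\delta'n}{2}+1\Big).$$
For large $n$ this is at least $(1-\delta)n/2$, and so is $\dim O$.
\end{proof}

\subsection{Subspaces that barely expand.}

Lemma~\ref{lem:zero} provides a barely expanding subspace of dimension about $n/2$. A binary search gives any other dimension.

\begin{lemma}\label{lem:expand}
For every fixed $\gamma>0$, the sets $\cV(n,b,b+\gamma n)$ with $0\leq b\leq n$ form a hitting family.
\end{lemma}
\begin{proof}
For $\gamma\geq1$ each set is the whole space. We show that if the statement holds for $\gamma$, then it holds for $\gamma'=\gamma/2+2\delta$, for any fixed $\delta\in(0,1)$. Finitely many iterations with a small enough $\delta$ then prove the lemma.

Let $a=\lfloor(1-\delta)n/2\rfloor$, so that $n-2a\leq2\delta n$ for large $n$. Consider the map $g(G,T^0,H)=GT^0H$. Here $G$ and $H$ are matrices of size $n$, and $T^0$ ranges over the tensors of the form
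$$T^0=\begin{pmatrix}0&B&*\\X&*&*\\ *&*&*\end{pmatrix},$$
with rows and columns cut into blocks of sizes $a,a,n-2a$. The image of $g$ contains $\cZ(n,\delta)$, so it is hitting. There are three cases.
\begin{itemize}
\item[(i)] If $b\leq a$, we restrict $X$ to the hitting set $\cV(a,b,b+\gamma a)$. Let $Y_X$ be the corresponding subspace and $W_X=\sum_kX_kY_X$. The slices of $T^0$ map $Y_X\oplus0\oplus0$ into $0\oplus W_X\oplus\cc^{n-2a}$.
\item[(ii)] If $a<b\leq2a$, we restrict $B$ to the hitting set $\cV(a,b-a,b-a+\gamma a)$. With similar notation, the slices of $T^0$ map $\cc^a\oplus Y_B\oplus0$ into $W_B\oplus\cc^a\oplus\cc^{n-2a}$.
\item[(iii)] If $b>2a$, then $b+\gamma'n\geq n$ and there is nothing to prove.
\end{itemize}
In the first two cases, a subspace of dimension $b$ is mapped into one of dimension at most $b+\gamma a+n-2a\leq b+\gamma'n$. Thus $GT^0H\in\cV(n,b,b+\gamma'n)$ for invertible $G$ and $H$, and hence for all $G$ and $H$ since this set is closed. We conclude by Lemma~\ref{lem:subst}.
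\end{proof}

\subsection{Splitting into small blocks.}

\begin{proposition}\label{prop:split}
Fix an integer $j\geq1$ and $\eta>0$, and let $e=\lceil(1+\eta)b\rceil$. Let $\cB_j$ be the set of tensors of size $jb$ of the form
$$\sum_{i=1}^{2j-1}G_iX^{(i)}H_i,$$
where the $X^{(i)}$ are tensors of size $e$ and $G_i,H_i$ are matrices. Then $\cB_j$ is hitting as $b\to\infty$.
\end{proposition}
\begin{proof}
We use induction on $j$. The set $\cB_1$ is the whole space. Let $j\geq2$ and $n=jb$. By Lemma~\ref{lem:expand} with $\gamma=\eta/j$, the set $\cV(n,b,e)$ is hitting.

Take $T\in\cV(n,b,e)$, with corresponding subspace $Y$. Choose an invertible matrix $(J_1\,|\,J_2)$ where the $b$ columns of $J_2$ span $Y$, and write its inverse as $\binom{S}{H}$. Then $T=(TJ_1)S+(TJ_2)H$. All columns of all slices of $TJ_2$ lie in one space of dimension at most $e$. After padding with zeros we can therefore write
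\begin{equation}\label{eq:peel}
T=T'S+GXH,
\end{equation}
where $T'$ has format $n\times(n-b)\times p$ and $X$ has size $e$. So the tensors of the form~\eqref{eq:peel} are a hitting set. We use this fact twice.

First, delete the last $b$ rows. The map $(T',S,G,X,H)\mapsto T'S+GXH$, where $T'$ now has size $n-b$, has a hitting image in the space of tensors of format $(n-b)\times n\times p$. By Lemma~\ref{lem:subst} we still obtain a hitting set, call it $\cB'$, when $T'$ is restricted to $\cB_{j-1}$.

Second, transpose all slices in~\eqref{eq:peel}. The map $(T'',S,G,X,H)\mapsto ST''+GXH$, where $T''$ has format $(n-b)\times n\times p$, has a hitting image in the space of tensors of size $n$. By Lemma~\ref{lem:subst} we still obtain a hitting set when $T''$ is restricted to $\cB'$. Its elements are sums of $(2j-3)+2$ restrictions of tensors of size $e$, so they belong to $\cB_j$.
\end{proof}

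The total size of the blocks is about twice the size of the tensor, however large $j$ is. This is why the constant in Theorem~\ref{th:hitting} will not depend on $p$.

\subsection{Making the blocks identical.}

\begin{proposition}\label{prop:copy}
Fix an integer $m\geq1$ and $\eta>0$, and let $d=\lceil(2+\eta)e\rceil$. Let $\cC_m$ be the set of tuples
$$(X,\ G_1XH_1,\ \ldots,\ G_mXH_m),$$
where $X$ has size $d$ and the $m$ restrictions have size $e$. Then $\cC_m$ is hitting as $e\to\infty$.
\end{proposition}
\begin{proof}
We begin with $m=1$. Choose $\delta>0$ such that $(1-\delta)(2+\eta)\geq2$. For tensors $Z$ of size $d$ and $X'$ of size $e$, and for matrices $A$ and $B$, let
$$g(Z,X',A,B)=(Z+AX'B,\ X').$$
This map is onto. By Lemmas~\ref{lem:zero} and~\ref{lem:subst}, its values with $Z\in\cZ(d,\delta)$ form a hitting set. For such a $Z$ we have $G_0ZH_0=0$, where $G_0$ and $H_0$ have rank $e$ and sizes $e\times d$ and $d\times e$. For generic $A$ and $B$ the matrices $G_0A$ and $BH_0$ are invertible, and then
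$$X'=(G_0A)^{-1}G_0\,(Z+AX'B)\,H_0(BH_0)^{-1}.$$
Hence this hitting set lies in the closure of $\cC_1$, and $\cC_1$ is hitting.

For $m\geq2$, consider the map
$$\big(X,X',(G_i,H_i)_{i<m}\big)\mapsto(X,\ G_1XH_1,\ \ldots,\ G_{m-1}XH_{m-1},\ X').$$
Its image is $\cC_{m-1}\times\cc^{e^2p}$, which is hitting by induction. Restricting $(X,X')$ to $\cC_1$ gives $\cC_m$, which is hitting by Lemma~\ref{lem:subst}.
\end{proof}

\subsection{Proof of the hitting set theorem.}\label{sec:hitproof}

We now prove Theorem~\ref{th:hitting}. Fix a small $\eta>0$ and set
$$j=2^{p-1},\qquad b=\lceil n/j\rceil,\qquad e=\lceil(1+\eta)b\rceil,\qquad d=\lceil(2+\eta)e\rceil.$$
Consider the map that sends tensors $W_\sigma$ of size $e$ and matrices $G_\sigma,H_\sigma$, indexed by $\sigma\in\{-1,1\}^p$, to the following tensor of size $n$:
\begin{equation}\label{eq:sum}
\sum_\sigma G_\sigma\,(W_\sigma)^\sigma H_\sigma.
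\end{equation}
There are $2j$ terms, and $W\mapsto W^\sigma$ is a bijection. The image therefore contains the top left $n\times n$ corner of every element of $\cB_j$, and it is hitting by Proposition~\ref{prop:split}.

By Proposition~\ref{prop:copy} with $m=2^p$ and Lemma~\ref{lem:subst}, we still have a hitting set if we require all the $W_\sigma$ to be restrictions of a common tensor $X$ of size $d$. In that case~\eqref{eq:sum} is a restriction of $\bigoplus_\sigma X^\sigma$. By Theorem~\ref{th:twist} its rank is at most
$$2^{p+1}d=4(1+\eta)(2+\eta)\,n+O(1).$$
For small $\eta$ and large $n$ this is at most $(8+\epsilon)n$.\qed

\subsection{The optimal constant.}

\begin{theorem}\label{th:hitting2}
Assume Hypothesis~\ref{hyp:sum}. For every $\epsilon>0$, the set of complex tensors of size $n$ and rank at most $(2+\epsilon)n$ is hitting.
\end{theorem}
\begin{proof}
Fix a small $\delta>0$. Define $d_{i+1}=\lfloor(2-\delta)d_i\rfloor$, and choose the least $d_0$ for which $d_{p+1}\geq n$. Then $d_0=n/(2-\delta)^{p+1}+O(1)$. By Lemma~\ref{lem:prime}, the complex triples of the form given in Hypothesis~\ref{hyp:sum} are a hitting set.

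Keeping only the third entry, we see that the sums of restrictions of two tensors of size $d_i$ are hitting among the tensors of size $d_{i+1}$. It follows by induction on $i$, applying Lemma~\ref{lem:subst} to each of the two summands, that the sums of restrictions of $2^i$ tensors of size $d_1$ are hitting among the tensors of size $d_{i+1}$. For $i=p$, this shows that the map~\eqref{eq:sum} has a hitting image when the $W_\sigma$ have size $d_1$.

Next, let $X=X_1\oplus X_2$, where $X_1$ and $X_2$ have size $d_0$. The tuples made of $X_1$, $X_2$ and $m$ restrictions of $X$ of size $d_1$ form a hitting set for every fixed $m$. For $m=1$ these are the triples above, and the induction on $m$ is the one in Proposition~\ref{prop:copy}. We may therefore require all the $W_\sigma$ to be restrictions of such an $X$. By Theorem~\ref{th:twist}, the rank of~\eqref{eq:sum} is then at most
$$2^{p+1}\cdot2d_0=\frac{2n}{(1-\delta/2)^{p+1}}+O(1).$$
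For small $\delta$ and large $n$ this is at most $(2+\epsilon)n$.
\end{proof}

\section{Decomposition algorithms}\label{sec:algo}

The tensors constructed in Section~\ref{sec:hitting} are far from generic, and a decomposition algorithm is allowed to fail on all of them. So we do not run the algorithm on these tensors. We extract from it a polynomial identity, which holds everywhere.

A \emph{program} is a sequence of steps, each of which produces a complex number. This number is the constant 1, an entry of the input $T$, the result of an arithmetic operation on two earlier values, or a root of a monic polynomial whose coefficients are earlier values. The \emph{length} of the program is its number of steps, where a root step of degree $k$ counts for $k$. Its \emph{degree} is the product of the degrees of its root steps. A \emph{run} is a choice of one root at each root step such that no division by zero occurs. The output is the last value.

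We say that a program \emph{succeeds} on a tuple $(u_i,v_i,w_i)_{i\leq r}$ if some run on the tensor~\eqref{eq:decomp} outputs the ratio $u_{i1}/u_{i2}$ for some $i$. This asks for much less than a decomposition.

\begin{proposition}\label{prop:equation}
Suppose that a program of length $s$ and degree $\Delta$ succeeds on a Zariski dense set of tuples $(u_i,v_i,w_i)_{i\leq r}$. Then the set of tensors of rank at most $r-1$ has an equation $P$ with $\tau(P)\leq(2s\Delta)^{O(1)}$.
\end{proposition}
\begin{proof}
We first remove divisions by carrying a numerator and a denominator for each value. For a root step, write the polynomial as $y^k+\sum_{i<k}(a_i/c)y^i$ with a common denominator $c$. Its roots are the numbers $z/c$, where $z$ is a root of the monic polynomial $z^k+\sum_{i<k}a_ic^{k-1-i}z^i$. We obtain a division-free program of length $O(s^2)$ and degree $\Delta$ that computes two values $N$ and $D$. Every run of the original program corresponds to a run of the new one in which $D\neq0$ and $N/D$ is the original output.

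Let $f_1(z_1),\ldots,f_h(z_h)$ be the polynomials at the root steps of the new program. Each $f_l$ is monic with coefficients in $\zz[T,z_1,\ldots,z_{l-1}]$. Hence
$$\mathcal{A}=\zz[T][z_1,\ldots,z_h]/(f_1,\ldots,f_h)$$
is a free $\zz[T]$-module of rank $\Delta$. For a new variable $x$, let $\chi(\lambda)\in\zz[T,x][\lambda]$ be the characteristic polynomial of multiplication by $Dx-N$. Write its lowest nonzero term as $Q(T,x)\lambda^j$.

We have $\tau(Q)\leq(2s\Delta)^{O(1)}$. Indeed, we can represent each value of the program by its multiplication matrix. Adjoining a root replaces the earlier matrices by block diagonal ones and introduces a block companion matrix. All these matrices have size at most $\Delta$, and the characteristic polynomial can be computed without divisions \cite{berkowitz84}.

We claim that $Q(T,\xi)=0$ whenever some run of the original program on a complex tensor $T$ outputs $\xi$. The specialization of $\mathcal{A}$ at $T$ is a product of local $\cc$-algebras, one for each run $\omega$ of the new program. If $\mu_\omega$ denotes their dimensions, then
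$$\chi(\lambda)=\prod_\omega(\lambda-D_\omega x+N_\omega)^{\mu_\omega}.$$
Since $\lambda^j$ divides this polynomial in $\cc[x,\lambda]$, the runs with $D_\omega=N_\omega=0$ have total multiplicity at least $j$. At $x=\xi$, the run with output $\xi$ contributes a further factor $\lambda$. It has not been counted yet, because it has $D_\omega\neq0$. This proves the claim.

A finite union of sets that are not Zariski dense is not Zariski dense. So the program succeeds on a dense set with one and the same index $i$, and by symmetry we may take $i=r$. By the claim, the rational function
$$Q\Big(\sum_{i=1}^ru_i\otimes v_i\otimes w_i,\ u_{r1}/u_{r2}\Big)$$
vanishes on a dense set, and hence identically. Now set $u_r=(x,1,0,\ldots,0)$, and let $v_r$ and $w_r$ be the first standard basis vectors. The polynomial
$$P(T,x)=Q(T+u_r\otimes v_r\otimes w_r,\ x)$$
vanishes for all $x$ when $\rk(T)\leq r-1$. It is nonzero because it is obtained from $Q$ by an invertible affine change of variables.
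\end{proof}

\begin{theorem}[hardness theorem]\label{th:precise}
Fix $p$, $t$ and $\epsilon>0$. Assume either Hypothesis~\ref{hyp:uov} and $r\geq(8+\epsilon)n$, or Hypothesis~\ref{hyp:sum} and $r\geq(2+\epsilon)n$. For all large enough $n$, no program of length and degree at most $n^t$ succeeds on a Zariski dense set of tuples $(u_i,v_i,w_i)_{i\leq r}$.
\end{theorem}
\begin{proof}
The equation given by Proposition~\ref{prop:equation} would contradict Theorem~\ref{th:hitting} or Theorem~\ref{th:hitting2}, applied with $\epsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:sharp}]
Suppose that a polynomial-time algebraic algorithm succeeds with positive probability on generic tuples. These tuples form a Zariski dense set. For given $n$ there are finitely many computation paths, determined by the outcomes of the coin flips and comparisons. Hence a single path gives a correct answer on a dense set.

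Along this path, take an output vector $u_i$ that depends on a bounded number of eigenvalues. Discard the comparisons and all steps on which $u_i$ does not depend, and append the division $u_{i1}/u_{i2}$, which is insensitive to scaling. Each remaining eigenvalue is a root of a characteristic polynomial of polynomial degree. We obtain a program of polynomial length and degree, in contradiction with Theorem~\ref{th:precise}.
\end{proof}

Only density was used. The same bounds therefore hold for an algebraic algorithm that succeeds with any positive probability on Gaussian components.

\section{Tensors with $n$ slices and worst-case complexity}\label{sec:cubic}

The construction of Section~\ref{sec:hitting} uses $2^p$ blocks and says nothing for $p=n$. With many slices, however, there is a cheaper way to grow a tensor. Appending a slice of the form $\sum_is_iM_i+E$, where the $M_i$ are the existing slices, increases the rank by at most $\rk(E)$. Indeed, the linear combination only requires one more coordinate in each existing term. This familiar fact also underlies H{\aa}stad's reduction \cite{hastad90}. We apply it in the three directions in turn. A similar recursion, with sparse noise in place of low-rank noise, is used to build trapdoored matrices \cite{vz25,bn25}.

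\begin{theorem}\label{th:prt}
Under Hypothesis~\ref{hyp:mr}, there are distributions on tensors of format $n\times n\times n$ and rank at most $(3\rho(n)+1)n$ that are pseudorandom over $\cF$.
\end{theorem}
\begin{proof}
Start from a uniform tensor of format $n_0\times n_0\times n_0$, where $n_0=\lfloor\sqrt n\rfloor$. Its rank is at most $n_0^2\leq n$. For $j=n_0+1,\ldots,n$, perform the following step in each of the three directions. In the chosen direction the current tensor has $j-1$ slices $M_i$, of size $a\times b$ with $a,b\in\{j-1,j\}$. Draw uniform scalars $s_i$ and a uniform $j\times j$ matrix $E$ of rank at most $\rho(j)$. Append the slice $\sum_is_iM_i+E'$, where $E'$ is the top left $a\times b$ corner of $E$. There are $L\leq3n$ steps, so the final rank is at most $n+3n\rho(n)$.

For $0\leq l\leq L$, let $\mu_l$ be the distribution obtained by replacing the tensor after step $l$ by a uniform one of the same format, and then performing the remaining steps. Thus $\mu_0$ is our distribution and $\mu_L$ is uniform. A circuit that distinguishes them with advantage $\alpha$ distinguishes some $\mu_{l-1}$ from $\mu_l$ with advantage at least $\alpha/(3n)$.

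Let $j,a,b$ be the parameters of step $l$. Given $j$ matrices of size $j$, take their $a\times b$ corners as slices and perform steps $l+1,\ldots,L$. These steps do not require a decomposition of the current tensor. The result has distribution $\mu_{l-1}$ if the matrices are distributed as in Hypothesis~\ref{hyp:mr}, and $\mu_l$ if they are uniform. Fix the best choice of the randomness used in these steps. Since $j\geq\sqrt n$, a distinguisher of polynomial size and inverse polynomial advantage would contradict the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cubic}]
Take $\rho=\lceil n^{\epsilon/3}\rceil$. For large $n$, the tensors of Theorem~\ref{th:prt} have rank at most $n^{1+\epsilon/2}$.

For (i), apply Lemma~\ref{lem:prime} to the parametrization~\eqref{eq:decomp}. It shows that the complex tensors of rank at most $n^{1+\epsilon/2}$ form a hitting set. We conclude as in Section~\ref{sec:algo}, since Proposition~\ref{prop:equation} holds for any $p$.

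At most $|K|^{3nr}$ tensors have rank at most $r$. A uniform tensor therefore has rank greater than $n^2/4$, except with probability $|K|^{-n^3/4}$. An algorithm as in (ii) would distinguish it from a tensor of rank at most $n^{1+\epsilon/2}$. So would an algorithm as in (iii), since its output can be checked. Both contradict Theorem~\ref{th:prt}.
\end{proof}

If Hypothesis~\ref{hyp:mr} holds for every $\rho=\omega(\log n)$, the same proof gives (i) for every $r=\omega(n\log n)$. Whether generic $n\times n\times n$ tensors of rank $100n$ can be decomposed efficiently remains open. By Theorem~\ref{th:main}, an algebraic algorithm for this problem would have to use an unbounded number of slices, unless Hypothesis~\ref{hyp:uov} fails. We also do not know whether the constant 2 can be obtained from Hypothesis~\ref{hyp:uov} alone, or whether the bound on the number of eigenvalues can be removed from the model.

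\end{document}
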